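\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\let \la=\lambda
\let \a=\alpha
\let \b=\beta
\let \f=\varphi
\newcommand{\e}{\varepsilon}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}

\begin{document}

\title[The polynomial Carleson operator on $L\log L$]
{The polynomial Carleson operator maps $L\log L$ into $L^1$}
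\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the polynomial Carleson operator associated with a Calder\'on-Zygmund operator, in any dimension and of any degree, maps $L\log L$ into $L^1$ locally. It follows that this operator admits a pointwise sparse domination by $L\log L$ averages, and that its $L^p$ norm is $O(p^2/(p-1))$. The endpoint estimate and the growth of the norm are optimal.
\end{abstract}

\keywords{Polynomial Carleson operator, sparse bounds, endpoint estimates.}
\subjclass[2020]{42B20, 42B25, 42A20}
\maketitle

\section{Introduction}
A pointwise sparse bound controls an operator by a sum
$$\sum_{Q\in\cS}\|f\|_{\Phi,Q}\chi_Q(x),\qquad
\|f\|_{\Phi,Q}=\inf\Big\{\la>0:\frac1{|Q|}\int_Q\Phi(|f|/\la)\le1\Big\}.$$
Here $\Phi$ is a Young function, and the cubes $Q\in\cS$ contain pairwise disjoint subsets of measure at least $c|Q|$. Lerner and Ombrosi showed that the admissible $\Phi$ are governed by the local behavior of the operator near $L^1$. For a sublinear operator $U$ and $\kappa\ge3$ they set
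$${\mathcal M}^{\#}_{U,\kappa}f(x)=\sup_{Q\ni x}\,\esssup_{x',x''\in Q}|U(f\chi_{\Rn\setminus\kappa Q})(x')-U(f\chi_{\Rn\setminus\kappa Q})(x'')|.$$
The following is a special case of \cite[Theorem 3.3]{LO}.

\vskip 2mm
\noindent
{\bf Theorem A}\,\cite{LO}.
{\it
Let ${\mathcal M}^{\#}_{U,\kappa}f\le CMf$, where $M$ is the Hardy-Littlewood maximal operator, and let
$\|U(f\chi_Q)\|_{L^{1,\infty}(Q)}\le C|Q|\|f\|_{\Phi,Q}$ for all $f$ and $Q$. Then every compactly supported $f\in L^{\Phi}$ satisfies
$|Uf|\le C'\sum_{Q\in\cS}\|f\|_{\Phi,Q}\chi_Q$ a.e., with a sparse family $\cS$ depending on $f$.
}
\vskip 2mm

For maximally modulated singular integrals the first hypothesis is immediate, and all the difficulty lies in the second. In \cite[Example 5.3]{LO} a weak type bound is assumed. In \cite[Example 5.4]{LO}, which concerns the classical Carleson operator, it comes from Antonov's theorem \cite{A}, with $\Phi(t)\sim t\log t\log\log\log t$. We prove a stronger local estimate for all polynomial modulations of all Calder\'on-Zygmund operators.

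Let $T$ be a linear operator bounded on $L^2(\Rn)$ and given, off the support of the function, by a kernel $K$ such that $|K(x,y)|\le C|x-y|^{-n}$ and, for some $\delta_0>0$,
$$|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le C\frac{|x-x'|^{\delta_0}}{|x-y|^{n+\delta_0}}$$
whenever $|x-x'|<|x-y|/2$. For $d\ge1$ the polynomial Carleson operator is
$$\cC_Tf(x)=\sup_{\deg P\le d}|T(e^{iP}f)(x)|.$$
To avoid questions of measurability we take $P$ with rational coefficients. Arbitrary real coefficients and maximal truncations are covered by Remark~\ref{trunc}.

The $L^p$ boundedness of $\cC_T$, $1<p<\infty$, is due to Carleson \cite{C} and Hunt \cite{Hu} for the Hilbert transform $H$ and $d=1$, and to Sj\"olin \cite{Sj} for $d=1$ and smooth homogeneous kernels. The case $d\ge2$ was a conjecture of Stein. After the work of Stein and Wainger \cite{SW} on phases with no linear term, it was settled by Lie \cite{Li3} on the line and by Zorin-Kranich \cite{Z} in general.

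Near $L^1$, the literature deals mostly with $T=H$ and $d=1$. In that case $\cC_T$ maps $L(\log L)^2$ into $L^1$ \cite{Li1}, and its weak $L^p$ norm is $O(1/(p-1))$ \cite{DF}. A recent preprint of OpenAI \cite{O} improves Antonov's theorem to the weak type bound $L\log L\to L^{1,\infty}$. Lie \cite[Conjecture 2]{Li2} conjectured the strong bound $L\log L\to L^1$ and proved it for lacunary frequencies. The purely quadratic phase, with no linear term, is studied in \cite{FKL}. For $\cC_T$ with $d\ge2$ we know of no published estimate on $L\log L$, weak or strong.

From now on $\Phi(t)=t\log(e+t)$. Our main theorem holds for all $n$, $d$ and $T$.

\begin{theorem}\label{main}
There is $C=C(n,d,T)$ such that for every cube $Q$ and every $f\in L\log L(Q)$,
$$\frac1{|Q|}\int_Q\cC_T(f\chi_Q)\,dx\le C\|f\|_{\Phi,Q}.$$
\end{theorem}

It has two consequences.

\begin{theorem}\label{sparse}
For every compactly supported $f\in L\log L$ there is a sparse family $\cS$ such that
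$$\cC_Tf(x)\le C(n,d,T)\sum_{Q\in\cS}\|f\|_{\Phi,Q}\chi_Q(x)\quad\text{for a.e. }x\in\Rn.$$
\end{theorem}

\begin{theorem}\label{lp}
For $1<p<\infty$ we have $\|\cC_T\|_{L^p\to L^p}\le C(n,d,T)\dfrac{p^2}{p-1}$.
\end{theorem}

Theorems \ref{main} and \ref{lp} cannot be improved even for the unmodulated Hilbert transform. We do not determine the optimal Orlicz class for the \emph{weak} type estimate; see \cite{K} for a lower bound.

Theorem \ref{main} says that the adjoint of the linearized operator takes bounded functions to exponentially integrable ones. We prove this by an iteration of John-Nirenberg type in which the measure of a level set is replaced by a capacity. This capacity tests the set against sums of many exponentials $e^{iP}$, and we show that it is halved at each step.

For $d\ge2$ there are two obstacles. The functions $e^{iP}$ do not split into orthogonal families, and two distant phases may become close on some subcubes and remain distant on others. Both are handled by a clustering lemma, Lemma \ref{cl}, which takes the place of the Hausdorff-Young inequality.

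No form of Carleson's theorem is used. The decomposition by density in Section 5 goes back to Fefferman \cite{F}. We pass to dyadic operators by Hyt\"onen's representation theorem; a reduction of this kind for the Hilbert kernel also appears in \cite{O}. The random sampling in Section 3 is Maurey's empirical method, and the chaining in Section 5 is the usual one from the theory of variational inequalities.

The capacity is introduced in Section 2, and the clustering lemma is proved in Section 3. Section 4 reduces Theorem \ref{main} to the halving of the capacity, which is established in Section 5. Section 6 contains the proofs of Theorems \ref{sparse} and \ref{lp}, and Section 7 gives examples.

\section{A capacity associated with polynomial phases}
We write $\langle f\rangle_{p,Q}^p=\frac1{|Q|}\int_Q|f|^p$, and $\ell_Q$, $c_Q$ for the side length and the center of $Q$. Unless stated otherwise, $C$ and the constants implied by $\lesssim$ depend only on $n$ and $d$.

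Let $\cP$ be the space of real polynomials of degree at most $d$ vanishing at the origin, and let $D=\dim\cP$. Each cube $J$ defines a norm
$$\|P\|_J=\sup_{x,y\in J}|P(x)-P(y)|$$
on $\cP$. A ball of radius $r\ge1$ in this norm is covered by $(3r)^D$ unit balls. By the equivalence of norms on $\cP$ and scaling, there is $C_0\ge1$ such that for $S\subset J$,
\begin{equation}\label{sc}
\|P\|_S\le\min\Big(1,C_0\frac{\ell_S}{\ell_J}\Big)\|P\|_J,\qquad
\|P\|_J\le C_0\Big(\frac{\ell_J}{\ell_S}\Big)^d\|P\|_S.
\end{equation}
We also use the van der Corput estimate \cite[Proposition 2.1]{SW}
\begin{equation}\label{vdc}
\Big|\frac1{|J|}\int_Je^{iP}\Big|\lesssim\|P\|_J^{-1/d}.
\end{equation}

A \emph{measure} on $\cP$ will mean a finitely supported complex measure $\a$. We denote by $\|\a\|$ its total variation and by $[\a]_J$ the largest $|\a|$-mass of a closed unit ball of $\|\cdot\|_J$. Put
$$\widehat\a(t)=\sum_P\a(P)e^{iP(t)}.$$
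Let $d_J\xi$ be the Lebesgue measure on $\cP$ normalized by $\int(1-\|\xi\|_J)_+d_J\xi=1$. The unit ball then has measure $D+1$. Define
$$F_J\a(\xi)=\sum_P\a(P)e^{iP(c_J)}(1-\|\xi-P\|_J)_+,\qquad \|\a\|_{J,q}=\|F_J\a\|_{L^q(d_J\xi)}.$$
Unlike $\|\a\|$, these seminorms see the cancellation between nearby phases. Directly from the definition,
\begin{equation}\label{triv}
\|\a\|_{J,1}\le\|\a\|,\qquad \|\a\|_{J,\infty}\le[\a]_J,
\end{equation}
and, for $S\subset J$ and $y\in J$,
\begin{equation}\label{frz}
\|\delta_P-e^{i(P-P')(y)}\delta_{P'}\|_{S,1}\lesssim\|P-P'\|_J.
\end{equation}
For $t\in J$ we have $\int(1-\|\xi\|_J)_+e^{i(\xi(t)-\xi(c_J))}d_J\xi\ge\cos1>\frac12$. Hence
\begin{equation}\label{inv}
|\widehat\a(t)|\le2\Big|\int F_J\a(\xi)e^{i(\xi(t)-\xi(c_J))}d_J\xi\Big|\le2\|\a\|_{J,1}\qquad(t\in J).
\end{equation}

Given $0<\gamma\le\frac1{3d(D+1)}$, define the capacity of a set $E\subset J$ by
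$$\capa_J(E)=\sup_{\a\ne0}\frac{\langle\chi_E\widehat\a\rangle_{3,J}}{\|\a\|^{1-\gamma}[\a]_J^{\gamma}}.$$
It will matter that the constants in the next lemma do not depend on $\gamma$.

\begin{lemma}\label{cap}
We have $(|E|/|J|)^{1/3}\le\capa_J(E)\lesssim1$. Moreover, if $1<q\le2$ and $\gamma=\tau/q'$ with $0<\tau\le\frac12$, then
\begin{equation}\label{trace}
\langle\chi_E\widehat\a\rangle_{3,J}\le C_{n,d,q}\capa_J(E)\|\a\|_{J,1}^{1-\tau}\|\a\|_{J,q}^{\tau}.
\end{equation}
\end{lemma}

\begin{proof}
For the lower bound take $\a=\delta_0$. For the upper bound let $\rho=[\a]_J/\|\a\|$. By (\ref{vdc}), $\langle\widehat\a\rangle_{2,J}^2\lesssim\|\a\|^2(r^D\rho+r^{-1/d})$ for all $r\ge1$. Taking $r=\rho^{-1/(D+1)}$ and using $|\widehat\a|\le\|\a\|$, we get $\langle\widehat\a\rangle_{3,J}^3\lesssim\|\a\|^3\rho^{3\gamma}$.

To prove (\ref{trace}), let $F=F_J\a$, let $v$ be its distribution function, and put $a=\|\a\|_{J,1}$, $b=\|\a\|_{J,q}$. Insert $F=\int_0^\infty(\sgn F)\chi_{\{|F|>\la\}}d\la$ into (\ref{inv}). Each layer has total mass $v(\la)$ and mass $O(1)$ on every ball of radius $2$. Approximating the layers by finitely supported measures, we obtain
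$$\langle\chi_E\widehat\a\rangle_{3,J}\lesssim\capa_J(E)\int_0^\infty v(\la)^{1-\gamma}d\la.$$
Let $\la_0^{q-1}=b^q/a$. By H\"older's inequality, the integral over $(0,\la_0)$ is at most $a^{1-\gamma}\la_0^{\gamma}=a^{1-\tau}b^{\tau}$. Since $v(\la)\le(b/\la)^q$, the rest is at most $\frac2{q-1}a^{1-\tau}b^\tau$.
\end{proof}

\section{A clustering lemma}
Let $I$ be a cube, let $\cS$ be a finite partition of $I$ into dyadic subcubes, and let $k\ge0$ be an integer. All cubes in this section are dyadic subcubes of $I$. Suppose that for each $\iota$ in a finite index set we are given
\begin{itemize}
\item a cube $J_\iota$, a phase $P_\iota\in\cP$, and a weight $0<\omega_\iota\le1$;
\item functions $h_{\iota,J}$, for finitely many $J\subset J_\iota$, such that $h_{\iota,J}$ vanishes outside $J$, is constant on the subcubes of $J$ of side $2^{-k}\ell_J$, and is constant on each $S\in\cS$.
\end{itemize}
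Put $h_\iota=\sum_Jh_{\iota,J}$. The part of this sum created inside $Q$ while $P_\iota$ is close to $\xi$ is denoted by
$$h_\iota[Q,\xi,r]=\sum_{J\subset Q:\ \|P_\iota-\xi\|_J\le r}h_{\iota,J}.$$
For any family of measures $(\a_S)_{S\in\cS}$ we call
$$v(\la)=\sum_{S\in\cS}|S|\int\chi_{\{|F_S\a_S|>\la\}}d_S\xi$$
its distribution function. Thus $\sum_S|S|\|\a_S\|_{S,q}^q=q\int_0^\infty\la^{q-1}v(\la)d\la$.

\begin{lemma}\label{cl}
There is $\sigma=\sigma(n,d)\in(0,\frac13)$ with the following property. Assume that $\Lambda\ge1$,
\begin{equation}\label{h1}
\sum_\iota\omega_\iota\big(|J_\iota|+\|h_\iota\|_{L^2}^2\big)\le N,
\end{equation}
and, for all $Q$, all $\xi\in\cP$ and all $r\ge1$,
\begin{equation}\label{h2}
\sum_\iota\omega_\iota\|h_\iota[Q,\xi,r]\|_{L^2}^2\le\Lambda r^{D+2}|Q|.
\end{equation}
Then the distribution function of $\a_S=\sum_\iota\omega_\iota h_\iota(c_S)\delta_{P_\iota}$ satisfies $v(\la)\le N/\la$ for $\la>0$, and
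$$v(\la)\lesssim2^{Ck}\Lambda N\la^{-1-3\sigma}\qquad(\la\ge1).$$
\end{lemma}

\begin{proof}
The first bound holds because $\sum_S|S|\|\a_S\|\le\sum_\iota\omega_\iota\|h_\iota\|_{L^1}\le N$. Let $\Lambda'=2^{kd(D+2)}\Lambda$. We will show that for every integer $R\ge2$ one can write $\a_S=\a_S'+\a_S''$ with
\begin{equation}\label{dec}
\sum_S|S|\|\a_S'\|_{S,1}\lesssim\Lambda'NR^{-1/(2d)},\qquad
\sum_S|S|\|\a_S''\|_{S,2}^2\lesssim\Lambda'NR^{C_1},
\end{equation}
where $C_1=C_1(n,d)\ge1$. Chebyshev's inequality with $R\sim\la^{1/(2C_1)}$ then proves the lemma with $3\sigma=1/(4dC_1)$. Put
$$\e=R^{-1/d},\qquad m=R^{D+4},\qquad R'=C_02^{kd}R.$$

\smallskip\noindent{\it Sampling.}
Retain each index independently with probability $\omega_\iota$. Then $\a_S$ is the expectation of $\sum h_\iota(c_S)\delta_{P_\iota}$, summed over the retained indices. By Jensen's inequality it suffices to decompose this random measure so that (\ref{dec}) holds in expectation. From now on only retained indices are considered. Set
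$$X=\sum_\iota\big(|J_\iota|+\|h_\iota\|_{L^2}^2\big),\qquad
Y=\sum_{\iota\ne\iota'}\|h_\iota[J_{\iota'},P_{\iota'},R']\|_{L^2}^2.$$
By (\ref{h1}), (\ref{h2}) and independence, $\EE X\le N$ and $\EE Y\lesssim\Lambda'R^{D+2}N$.

\smallskip\noindent{\it Clusters.}
Say that $\iota$ is present at $J$ if $J\subset J_\iota$. Going down from $I$, we partition the indices present at each cube into open and closed clusters. At $J$, start from the partition at the parent of $J$ (empty if $J=I$), and add every $\iota$ with $J_\iota=J$ as an open singleton. As long as two different open clusters contain indices with $\|P_\iota-P_{\iota'}\|_J\le R$, merge them, and declare the union closed if it has at least $m$ elements. Closed clusters never change.

An open cluster has fewer than $m$ elements, and a closed one has between $m$ and $2m$. In the norm $\|\cdot\|_J$, each cluster at $J$ has diameter at most $2mR$, and different open clusters are more than $R$ apart.

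\smallskip\noindent{\it Cancellation within clusters.}
For a cluster $G$ put $f_G=\sum_{\iota\in G}h_\iota e^{iP_\iota}$. We claim that
\begin{equation}\label{en}
{\mathcal E}:=\sum_{S\in\cS}\ \sum_{G\text{ cluster at }S}\int_S|f_G|^2\lesssim\e mX+\e^{-1}Y.
\end{equation}
Fix $\iota\ne\iota'$ with $J_{\iota'}\subset J_\iota$, and put $P=P_\iota-P_{\iota'}$. Let $\Omega$ be the union of those $S\in\cS$ at which $\iota$ and $\iota'$ lie in one cluster. Write $h_\iota=e_1+l_1$ and $h_{\iota'}=e_2+l_2$, where
$$l_1=h_\iota[J_{\iota'},P_{\iota'},R'],\qquad l_2=h_{\iota'}[J_\iota,P_\iota,R'].$$
We first show that
\begin{equation}\label{early}
\Big|\int_\Omega e_1\overline{e_2}\,e^{iP}\Big|\lesssim\e\int_\Omega|e_1||e_2|.
\end{equation}
If $\|P\|_{J_{\iota'}}\le R'$, then $e_2=0$. Otherwise, on $J_{\iota'}$ both $e_1$ and $e_2$ involve only cubes $J$ with $\|P\|_J>R'$. By (\ref{sc}) they are therefore constant on every cube $Q'\subset J_{\iota'}$ with $\|P\|_{Q'}\le R$.

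The set $\Omega$ is a disjoint union of cubes $Q$ at which the two indices come into one cluster for the first time. Each of these satisfies $\|P\|_Q\gtrsim R$. Indeed, either $Q=J_{\iota'}$, or the indices lay in different open clusters at the parent of $Q$. Partition $Q$ into the maximal subcubes $Q'$ that belong to $\cS$ or satisfy $\|P\|_{Q'}\le R$. On each $Q'$ the functions $e_1,e_2$ are constant, and $\|P\|_{Q'}\gtrsim R$ by maximality. So (\ref{early}) follows from (\ref{vdc}).

Since $h_\iota\overline{h_{\iota'}}=h_\iota\overline{l_2}+l_1\overline{e_2}+e_1\overline{e_2}$, we obtain
$$\Big|\int_\Omega h_\iota\overline{h_{\iota'}}e^{iP}\Big|\lesssim
\e\int_\Omega(|h_\iota|^2+|h_{\iota'}|^2)+\e^{-1}\big(\|l_1\|_{L^2}^2+\|l_2\|_{L^2}^2\big).$$
Sum over all pairs, recalling that clusters have at most $2m$ elements. The diagonal terms of ${\mathcal E}$ contribute at most $X$. This proves (\ref{en}). By the choice of $m$, it follows that $\EE{\mathcal E}\lesssim\Lambda'\e mN$.

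\smallskip\noindent{\it The decomposition.}
Let $s$ be the least integer with $2^s\ge mR^2$, and let $S^*$ be the ancestor of $S$ of side $2^s\ell_S$. An index present at $S$ is of the first kind if it lies in a closed cluster at $S^*$, of the second kind if it lies in an open cluster at $S^*$, and of the third kind if it is not present at $S^*$. If $2^s\ell_S>\ell_I$, all indices are of the third kind. Let $\a_S'$ be the contribution of the first kind, and $\a_S''$ the rest.

A cluster $G$ closed at $S^*$ is also a cluster at $S$, and has $\|\cdot\|_S$-diameter $O(1/R)$. By (\ref{frz}), for every $y\in S$,
$$\Big\|\sum_{\iota\in G}h_\iota(y)\delta_{P_\iota}\Big\|_{S,1}\lesssim|f_G(y)|+\frac1R\sum_{\iota\in G}|h_\iota(y)|.$$
If $n_S$ is the number of closed clusters at $S$, then $\sum_S|S|n_S\le X/m$. By the Cauchy-Schwarz inequality,
$$\sum_S|S|\|\a_S'\|_{S,1}\lesssim(X/m)^{1/2}{\mathcal E}^{1/2}+X/R.$$
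The expectation of the right-hand side is $\lesssim\Lambda'N\e^{1/2}$, as required.

For each of the other two kinds we use
\begin{equation}\label{pairs}
\Big\|\sum_\iota h_\iota(c_S)\delta_{P_\iota}\Big\|_{S,2}^2\lesssim\sum_{\iota,\iota':\ \|P_\iota-P_{\iota'}\|_S\le2}|h_\iota(c_S)|^2,
\end{equation}
with all indices of the kind in question. A unit ball of $\|\cdot\|_{S^*}$ contains the phases of fewer than $m$ indices of the second kind. By (\ref{sc}), each such $\iota$ therefore occurs $O(R^C)$ times on the right of (\ref{pairs}). After multiplying by $|S|$ and summing, we get $O(R^CX)$.

For a pair of the third kind occurring in (\ref{pairs}), we have $\ell_{J_\iota}\le2^s\ell_S$. Hence
$$h_\iota=h_\iota[Q_{\iota'},P_{\iota'},2C_02^{sd}],$$
where $Q_{\iota'}$ is the ancestor of $J_{\iota'}$ of side $\min(2^s\ell_{J_{\iota'}},\ell_I)$. By (\ref{h1}), (\ref{h2}) and independence, the expected total contribution of these pairs, including $\iota=\iota'$, is $\lesssim N+\Lambda R^CN$. This proves (\ref{dec}).
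\end{proof}

For the rest of the paper we fix $q=1+\sigma$.

\begin{cor}\label{mon}
For every measure $\a$ and every finite family of disjoint dyadic subcubes $S$ of $I$,
$$\sum_S|S|\|\a\|_{S,q}^q\lesssim[\a]_I^{q-1}\|\a\|\,|I|.$$
\end{cor}

\begin{proof}
We may assume that $[\a]_I=1$ and that the cubes form a partition of $I$. Apply Lemma \ref{cl} with $k=0$ to the indices $P\in\supp\a$, taking $J_P=I$, $\omega_P=|\a(P)|$ and the single function $h_{P,I}=\sgn\a(P)\chi_I$. The hypotheses hold with $N=2\|\a\||I|$ and $\Lambda=3^D$. It remains to integrate the distribution function.
\end{proof}

Corollary \ref{mon} is a dual relative of the decoupling inequalities for polynomial phases at large exponents, cf. \cite{BDG}. We do not use those results.

\section{Proof of Theorem \ref{main}}
Fix a dyadic lattice and $k\ge1$. Let $\cD_k$ consist of the cubes in every $k$th generation, and let $\cD_k(I)$ denote those contained in $I\in\cD_k$. A \emph{model operator of complexity $k$} is a finite sum
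$$\sum_{J\in\cD_k}A_J,\qquad A_Jf(x)=\int K_J(x,t)f(t)dt,$$
with the following properties. The kernel $K_J$ satisfies $|K_J|\le|J|^{-1}\chi_{J\times J}$ and is constant on products of dyadic cubes of side $2^{-k}\ell_J$. Moreover, for all $|\e_J|\le1$,
\begin{equation}\label{mod}
\|A_*f\|_{L^2}\le\|f\|_{L^2},\qquad\text{where}\quad A_*f=\sup_{s>0}\Big|\sum_{\ell_J\ge s}\e_JA_Jf\Big|.
\end{equation}

Fix a model operator, a function $g$ with $|g|\le1$, and a measurable map $x\mapsto P_x\in\cP$ with finitely many values. Put
$$u_J(t)=\int K_J(x,t)g(x)e^{iP_x(t)}dx,$$
so that $|u_J|\le\chi_J$. For $t\in I\in\cD_k$ let $I=J_0\supset J_1\supset\cdots$ be the cubes of $\cD_k(I)$ containing $t$, and put $U_a=\sum_{b<a}u_{J_b}(t)$. The $\rho$-variation of a sequence is
$$V_\rho(y_a)=\sup_{a_0<a_1<\cdots}\Big(\sum_i|y_{a_{i+1}}-y_{a_i}|^\rho\Big)^{1/\rho}.$$

\begin{lemma}\label{key}
For every $\delta>0$ there are $\gamma=\gamma(n,d,\delta)$ and $1\le L\le C_{n,d,\delta}2^{\delta k}$ with the following property. Let $E_J\subset J$, $J\in\cD_k(I)$, be sets such that $E_{J'}\subset E_J$ for $J'\subset J$ and $\capa_J(E_J)\le\Psi$. Let $B$ be the set of $t\in I$ such that, for some $a$,
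$$V_3(U_0,\dots,U_a)>L\quad\text{and}\quad t\in E_{J_a}.$$
Then $\capa_I(B)\le\Psi/2$.
\end{lemma}

We prove this in the next section.

\begin{proof}[Proof of Theorem \ref{main}]
Let $E_I^0=I$. For $m\ge1$ let $E_I^m$ be the set of $t\in I$ for which there are $0\le a_0<\dots<a_m$ with $V_3(U_{a_{i-1}},\dots,U_{a_i})>L$ for $1\le i\le m$. For each $m$ the sets $E_J^m$ are nested as in Lemma \ref{key}, and $E_I^{m+1}$ is contained in the corresponding set $B$. By Lemmas \ref{cap} and \ref{key}, $\sup_I\capa_I(E_I^m)\lesssim2^{-m}$, and so $|E_I^m|\lesssim8^{-m}|I|$.

The increments of $U_a$ are at most $1$. Stopping each time $U_a$ has moved by more than $L$, we see that $\sup_a|U_a|\le m(L+1)$ outside $E_I^m$. Therefore
\begin{equation}\label{exp}
\Big|\Big\{t\in I:\Big|\sum_{J\subset I}u_J(t)\Big|>2mL\Big\}\Big|\lesssim8^{-m}|I|.
\end{equation}

Suppose now that $f$ and $g$ are supported in an arbitrary cube $Q$. The cubes with $\ell_J>\ell_Q$ contribute $O(1)$ to $\sum_J|u_J|$, because $|u_J|\le|Q|\chi_J/|J|$. Apply (\ref{exp}) to the maximal cubes of $\cD_k$ that meet $Q$ and have side at most $\ell_Q$. Their total measure is at most $3^n|Q|$. By the duality of $L\log L$ and $\exp L$,
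\begin{equation}\label{form}
\Big|\sum_P\int_{\{P_x=P\}}g\sum_JA_J(e^{iP}f)\,dx\Big|=\Big|\int f\sum_Ju_J\,dt\Big|\le C_{n,d,\delta}2^{\delta k}|Q|\|f\|_{\Phi,Q}.
\end{equation}

We use the dyadic representation theorem \cite{Hy1,Hy2} in the following form. There are $C_T$ and $\delta_1>0$ such that, for all $f_1,f_2\in L^2$,
$$\langle Tf_1,f_2\rangle=C_T\,\EE\Big(\sum_{i,j\ge0}2^{-\delta_1\max(i,j)}\langle S^{ij}f_1,f_2\rangle+\langle\Pi_{b_1}f_1,f_2\rangle+\langle\Pi_{b_2}^*f_1,f_2\rangle\Big).$$
The expectation is over random dyadic lattices, $\Pi_{b_1},\Pi_{b_2}$ are dyadic paraproducts with symbols of $BMO$ norm at most $1$, and $S^{ij}=\sum_JA_J$ is a cancellative shift. That is,
$$A_Jf=\sum a_{J'J''J}\langle f,h_{J'}\rangle h_{J''},\qquad|a_{J'J''J}|\le\frac{(|J'||J''|)^{1/2}}{|J|},$$
where the sum is over the Haar functions of the subcubes $J',J''$ of $J$ of sides $2^{-i}\ell_J$ and $2^{-j}\ell_J$.

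Let $k=\max(i,j)+1$. Up to a dimensional constant, a finite part of $S^{ij}$ is a sum of $k$ model operators of complexity $k$, and a finite part of $\Pi_{b_1}$ or $\Pi_{b_2}^*$ is a model operator of complexity $1$. Indeed, for $S^{ij}$ and $\Pi_{b_1}$ the truncated sums in (\ref{mod}) form an $L^2$ bounded martingale, and Doob's inequality applies. For $\Pi_{b_2}^*$ the Carleson embedding theorem bounds even $\sum_J|A_Jf|$ in $L^2$.

All these series converge strongly. Taking $\delta=\delta_1/2$ in (\ref{form}) and summing over $i,j$, we get for $f\in L^2(Q)$
$$\Big|\sum_P\int_{\{P_x=P\}}g\,T(e^{iP}f)\,dx\Big|\le C(n,d,T)|Q|\|f\|_{\Phi,Q}.$$
A suitable choice of $g$ and $P_x$ turns the left-hand side into the integral over $Q$ of the maximum of $|T(e^{iP}f)|$ over any given finite set of polynomials. The resulting bound extends to $f\in L\log L(Q)$ by density, the weak type $(1,1)$ of $T$, and Fatou's lemma. Monotone convergence finishes the proof.
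\end{proof}

\section{Proof of Lemma \ref{key}}
By dilation we may assume that $|I|=1$. Fix a measure $\a$ with $[\a]_I=1$, and put $N=\|\a\|$ and $\f=\widehat\a$. We have to show that
\begin{equation}\label{goal}
\|\chi_B\f\|_{L^3}\le\tfrac12\Psi N^{1-\gamma}.
\end{equation}
Here $\gamma=\tau/q'$, where $\tau\le\min\big(\frac1{50},\frac1{3d(D+1)}\big)$ will be chosen later. Fix a generation of $\cD_k(I)$ from which on all $K_J$ vanish. We call it the last generation and ignore all smaller cubes.

The following chaining inequality will be used twice. Let $\cG\subset\cD_k(I)$ be closed under passing to larger cubes of $\cD_k(I)$, and let $f_J$ be a function on $J$ for each $J\in\cG$. Denote by $V_\rho^Ef(t)$ the $\rho$-variation of $f_J(t)$ along those $J\in\cG$ for which $t\in E_J$. Let $\{I\}=\cS_0\subset\cS_1\subset\dots\subset\cG$, and let $\pi_lJ$ be the smallest cube of $\cS_l$ containing $J$. If $f_{\pi_lJ}\to f_J$ on $J$ as $l\to\infty$, then
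\begin{equation}\label{chain}
V_\rho^Ef\le2\sum_{l\ge1}\Big(\sum_{S\in\cS_l\setminus\cS_{l-1}}\chi_{E_S}|f_S-f_{\pi_{l-1}S}|^\rho\Big)^{1/\rho}.
\end{equation}
Indeed, $f_J-f_I=\sum_l(f_{\pi_lJ}-f_{\pi_{l-1}J})$. The $l$th term equals $f_S-f_{\pi_{l-1}S}$ as long as $\pi_lJ=S$, and then $E_J\subset E_S$.

\subsection*{Step 1: removing crowded phases}
For $\xi\in\cP$ set
$$w_J(\xi)=\sum_\eta|\a(\eta)|(1+\|\xi-\eta\|_J)^{-D-1}.$$
Then $w_I\lesssim1$, $\int w_J\,d_J\xi\lesssim N$, and $w_J$ increases as $J$ shrinks. Let $A\ge\max(e,\sup w_I)$ be a large constant, and define
$$\vartheta_J(\xi)=\frac1{\log A}\int_A^{A^2}\chi_{\{w_J(\xi)\le s\}}\frac{ds}s,\qquad\a_J=\vartheta_J\a,\qquad\f_J=\widehat{\a_J}.$$
Thus $\a_I=\a$, the weights $\vartheta_J$ decrease as $J$ shrinks, and $[\a_J]_J\lesssim A^2$. Since $\log w_J$ is $(D+1)$-Lipschitz,
\begin{equation}\label{lip}
|\vartheta_J(\xi)-\vartheta_J(\xi')|\lesssim\|\xi-\xi'\|_J/\log A.
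\end{equation}
For $S\in\cD_k(I)$ define on $S$ the function
$$W_S=\sum_{S\subsetneq J\subset I}\f_Ju_J.$$

Young's inequality \cite{Y} states that, because $\frac34+\frac13>1$,
$$\Big|\sum_{a'\le b<a''}(y_b-y_{a'})(U_{b+1}-U_b)\Big|\le CV_{4/3}(y_{a'},\dots,y_{a''})V_3(U_{a'},\dots,U_{a''}).$$
We apply it with $y_b=\f_{J_b}(t)$. The sequence $W_{J_b}(t)-\f(t)U_b$ has increments $(y_b-y_0)(U_{b+1}-U_b)$. Hence its $3$-variation over $0\le b\le a$ is at most $CV_{4/3}(y_0,\dots,y_a)V_3(U_0,\dots,U_a)$.

For $t\in B$ let $a$ be the least index with $V_3(U_0,\dots,U_a)>L$. Then $t\in E_{J_a}$, and this variation is at most $L+1\le2L$. Consequently
\begin{equation}\label{young}
|\f(t)|\le L^{-1}V_3\big(W_{J_0}(t),\dots,W_{J_a}(t)\big)+C_2V^E_{4/3}\f(t),
\end{equation}
where $C_2\ge1$ is absolute and $V^E_{4/3}\f$ refers to the family $(\f_J)_{J\in\cD_k(I)}$.

\subsection*{Step 2: the variation of $\f_J$ is small}
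In this step the implied constants do not depend on $A$ or $\tau$. Consider disjoint cubes $S\in\cD_k(I)$ and measures $\b_S$ such that
\begin{equation}\label{cond}
a_S:=\|\b_S\|_{S,1}/N\le1,\qquad\sum_S|S|\|\b_S\|_{S,q}^q\lesssim A^2N.
\end{equation}
Note that $N^{1-\tau}N^{\tau/q}=N^{1-\gamma}$, $6-6\tau\ge5$ and $6\tau\le q$. By (\ref{trace}) and the inequalities of Cauchy-Schwarz and H\"older,
\begin{equation}\label{disj}
\Big\|\sum_S\chi_{E_S}|\widehat{\b_S}|\Big\|_{L^3}\lesssim\Psi N^{1-\gamma}A^{2\tau}\Big(\sum_S|S|a_S^5\Big)^{1/6}.
\end{equation}

First take $\b_S=\a-\a_S$. Then (\ref{cond}) holds by Corollary \ref{mon} and (\ref{triv}). By (\ref{lip}), $F_S\b_S$ differs from $(1-\vartheta_S)F_S\a$ by $O(N/\log A)$ in $L^1(d_S\xi)$. The function $1-\vartheta_S$ vanishes outside $\{w_S>A\}$, a set of measure $O(N/A)$. Using Corollary \ref{mon} again, we get
\begin{equation}\label{small}
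\sum_S|S|a_S\lesssim\frac1{\log A}+\frac1N\Big(\frac NA\Big)^{1/q'}\sum_S|S|\|\a\|_{S,q}\lesssim\frac1{\log A}.
\end{equation}

For $0\le s<1$ let $\cS(s)$ be the family of maximal cubes $S\in\cD_k(I)$ with $\|\a_S\|\le(1-s)N$. Let $\cS_l=\bigcup_{0\le i<2^l}\cS(i2^{-l})$. Then $\|\a_{\pi_lJ}-\a_J\|\le2^{-l}N$ for all $J$.

If $S\in\cS(i2^{-l})\setminus\cS_{l-1}$, then $i$ is odd and $\pi_{l-1}S\in\cS((i-1)2^{-l})$. For fixed $l$ and $i$, the measures $\b_S=\a_{\pi_{l-1}S}-\a_S$ satisfy (\ref{cond}) with $a_S\le2^{1-l}$. This follows from (\ref{triv}) and from Corollary \ref{mon} applied in each cube of $\cS((i-1)2^{-l})$. Hence
$$\Big\|\sum_{S\in\cS(i2^{-l})\setminus\cS_{l-1}}\chi_{E_S}|\f_S-\f_{\pi_{l-1}S}|\Big\|_{L^3}\lesssim\Psi N^{1-\gamma}A^{2\tau}\min\big(2^{-5l/6},(\log A)^{-1/6}\big).$$
The first bound is (\ref{disj}). For the second, compare both $\f_S$ and $\f_{\pi_{l-1}S}$ with $\f$, and use (\ref{disj}) and (\ref{small}) for the families $\cS(i2^{-l})$ and $\cS((i-1)2^{-l})$.

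There are at most $2^l$ values of $i$. By (\ref{chain}) and Minkowski's inequality,
\begin{align*}
\|V^E_{4/3}\f\|_{L^3}&\lesssim\Psi N^{1-\gamma}A^{2\tau}\sum_l2^{3l/4}\min\big(2^{-5l/6},(\log A)^{-1/6}\big)\\
&\lesssim\Psi N^{1-\gamma}A^{2\tau}(\log A)^{-1/60}.
\end{align*}
We can therefore fix $A=A(n,d)$ so that, whenever $A^{2\tau}\le2$,
\begin{equation}\label{var1}
C_2\|V^E_{4/3}\f\|_{L^3}\le\tfrac16\Psi N^{1-\gamma}.
\end{equation}
From now on $A$ is absorbed in the implied constants.

\subsection*{Step 3: decomposition by density}
Consider the points $z=(x,\eta,s)$ of $Z=I\times\supp\a\times[A,A^2]$, with the measure $\mu=dx\otimes|\a|\otimes\frac{ds}{s\log A}$ of total mass $N$. Put
$$P_z=P_x+\eta,\qquad c(z)=g(x)\sgn\a(\eta),\qquad Z_J=\{z:x\in J,\ w_J(\eta)\le s\}.$$
Then
$$\f_J(t)u_J(t)=\int_{Z_J}K_J(x,t)c(z)e^{iP_z(t)}d\mu(z).$$

For each $j\ge1$ we select finite families $\Theta_j(J)$ of \emph{tops}, going down through all dyadic subcubes $J$ of $I$, not only those in $\cD_k$. Call $(J,\xi)$ $j$-heavy if
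$$\mu\{z:x\in J,\ \|P_z-\xi\|_J\le2^j\}>2^{-j}|J|.$$
At $J$, start from the family of its parent (empty if $J=I$). As long as there is a $j$-heavy pair $(J,\xi)$ with $\|\xi-P_\theta\|_J>2^{j+1}$ for all tops $\theta$ in the family, add a new top $\theta$ with $(J_\theta,P_\theta)=(J,\xi)$. The sets $\{z:x\in J_\theta,\ \|P_z-P_\theta\|_{J_\theta}\le2^j\}$ are pairwise disjoint. So the process stops, and for each $j$
\begin{equation}\label{count}
\sum_\theta|J_\theta|\le2^jN.
\end{equation}

For $x\in J$, say that $z$ is $j$-captured at $J$ if $\|P_z-P_\theta\|_J\le3\cdot2^j$ for some $\theta\in\Theta_j(J)$. This property passes to the subcubes containing $x$. Let $\theta_j(z)$ be the first such top at the largest cube where $z$ is $j$-captured.

For $J\in\cD_k(I)$ above the last generation, let $Z_J^j$ be the set of $z\in Z_J$ for which $j$ is the least index such that $z$ is $j$-captured at $J$. Since $P_z$ takes finitely many values, finitely many of these sets partition $Z_J$ up to a null set. For $S\subset Q$ in $\cD_k(I)$ define
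$$\b^j_{Q,S}=\sum_{S\subsetneq J\subset Q}\int_{Z_J^j}K_J(x,c_S)c(z)\delta_{P_z}d\mu(z),\qquad W_S^j=\widehat{\b^j_{I,S}}.$$
On $S$ we have $W_S=\sum_jW_S^j$ and $W^j_S-W^j_Q=\widehat{\b^j_{Q,S}}$.

We claim that for every dyadic $Q\subset I$, every $\xi\in\cP$ and every $r\ge1$,
\begin{equation}\label{dens}
\mu\Big(\bigcup_{J\subset Q}\{z\in Z_J^j:\|P_z-\xi\|_J\le r\}\Big)\lesssim2^{-j}r^{D+2}|Q|.
\end{equation}
Fix $x\in Q$ and $s$. Among the pairs $(\eta,J)$ occurring in this union choose $(\eta',J')$ with $J'$ smallest. Every $\eta$ that occurs satisfies $\|\eta-\eta'\|_{J'}\le2r$, and $w_{J'}(\eta')\le A^2$. So these $\eta$ have $|\a|$-mass $O(r^{D+1})$. This proves (\ref{dens}) if $j=1$ or $r\ge2^{j-1}$.

Let $j\ge2$ and $r<2^{j-1}$. If $(J',\xi)$ is $(j-1)$-heavy, $x\in J\subset J'$ and $\|P_z-\xi\|_J\le r$, then $z$ is $(j-1)$-captured at $J$. So no $J\subset J'$ contributes to the union. Partition $Q$ into the maximal dyadic cubes $Q'$ such that $(Q',\xi)$ is $(j-1)$-heavy or $Q'$ is in the last generation. If $Q'=Q$, the union is empty. Otherwise, a point of the union with $x\in Q'$ satisfies $\|P_z-\xi\|_{Q''}\le r$, where $Q''$ is the dyadic parent of $Q'$. As $(Q'',\xi)$ is not $(j-1)$-heavy, such points have measure at most $2^{1-j+n}|Q'|$. This proves (\ref{dens}).

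\subsection*{Step 4: freezing the phases}
Fix $j$ and an integer $b\ge0$, and write $\theta(z)=\theta_j(z)$. Split $Z_J^j$ into the sets
$$G_{\theta,J}=\{z\in Z_J^j:\theta(z)=\theta,\ \|P_z-P_\theta\|_J\le2^{-b}\}$$
and the remainder $Y_J$. By (\ref{sc}), each $z$ lies in $O(j+b)$ of the sets $Y_J$, and
\begin{equation}\label{err}
\sum_{\theta,J}\int_{G_{\theta,J}}\|P_z-P_\theta\|_J\,d\mu\lesssim2^{-b}N.
\end{equation}
On $G_{\theta,J}$ we will replace $\delta_{P_z}$ by $e^{i(P_z-P_\theta)(x)}\delta_{P_\theta}$, using (\ref{frz}). The coefficient of $\delta_{P_\theta}$ that results is
$$f_{\theta,J}(t)=\int_{G_{\theta,J}}K_J(x,t)c(z)e^{i(P_z-P_\theta)(x)}d\mu(z).$$
It vanishes unless $J\subset J_\theta$. We claim that for all $|\e_J|\le1$,
\begin{equation}\label{bes}
\Big\|\sum_J\e_Jf_{\theta,J}\Big\|_{L^2}^2\lesssim2^{-j}\mu(G),\qquad\text{where}\quad G=\bigcup_{\e_J\ne0}G_{\theta,J}.
\end{equation}

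Indeed, for $\psi\in L^2$,
$$\Big|\int\psi\sum_J\e_Jf_{\theta,J}\Big|\le\int_G\Big|\sum_{J:\,z\in G_{\theta,J}}\e_JA_J\psi(x)\Big|d\mu(z).$$
For fixed $z$, the cubes in the inner sum are consecutive in $\cD_k$. Let $J(z)$ be the smallest. All terms except that of $J(z)$ are constant on $J(z)$, so the inner sum is at most $\inf_{J(z)}F$ in modulus, where $F=2A_*\psi+M\psi$. Apply (\ref{dens}), with $\xi=P_\theta$ and $r=1$, to the maximal dyadic subcubes of $I$ contained in $\{F>\la\}$. This gives
$$\mu\{z\in G:\inf_{J(z)}F>\la\}\lesssim2^{-j}|\{F>\la\}|.$$
Now (\ref{bes}) follows from the Cauchy-Schwarz inequality and (\ref{mod}).

\subsection*{Step 5: decay in $j$}
Let $\cF\subset\cD_k(I)$ be a disjoint family, let $\e_J\in\{0,1\}$, and put
$$\b_S=\sum_{S\subsetneq J\subset I}\e_J\int_{Z_J^j}K_J(x,c_S)c(z)\delta_{P_z}d\mu(z).$$
We show that
\begin{equation}\label{decay}
\sum_{S\in\cF}|S|\|\b_S\|_{S,q}^q\lesssim2^{Ck}j^22^{-j\sigma}N.
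\end{equation}
Complete $\cF$ to a partition by cubes of the last generation, and set $\e_J=0$ whenever $J$ lies in a cube of $\cF$. Let $\widetilde\b_S$ be obtained from $\b_S$ by the replacement of Step 4. By (\ref{frz}) and (\ref{err}),
\begin{equation}\label{err2}
\sum_S|S|\|\b_S-\widetilde\b_S\|_{S,1}\lesssim2^{-b}N.
\end{equation}

The family $2^j\widetilde\b_S$ has the form considered in Lemma \ref{cl}, with two types of indices.
\begin{itemize}
\item Each top $\theta$ is an index with cube $J_\theta$, phase $P_\theta$, weight $1$, and functions $h_{\theta,J}=2^j\e_Jf_{\theta,J}$.
\item Each pair $\iota=(J,P)$ such that $Y_\iota=Y_J\cap\{P_z=P\}$ has positive measure is an index with cube $J$, phase $P$, and weight $\omega_\iota=2^j\mu(Y_\iota)/(C|J|)$. By (\ref{dens}) we can choose $C$ so that $\omega_\iota\le1$. This index carries the single function $h_{\iota,J}=2^j\omega_\iota^{-1}\e_J\int_{Y_\iota}K_J(x,\cdot)c(z)d\mu$, which is $O(\chi_J)$.
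\end{itemize}
The sets $G_{\theta,J}$ belonging to different tops are disjoint, and the sets $Y_J$ have overlap $O(j+b)$. By (\ref{count}) and (\ref{bes}), the left-hand side of (\ref{h1}) is $\lesssim(j+b)2^jN$. In the same way, the left-hand side of (\ref{h2}) is at most $C(j+b)2^j$ times the measure in (\ref{dens}), taken with $r+1$ in place of $r$. So (\ref{h2}) holds with $\Lambda\lesssim j+b$.

Let $v$ be the distribution function of $(2^j\b_S)$. For $\la\le1$, take $b=0$. Then Lemma \ref{cl} and (\ref{err2}) give $v(\la)\lesssim j2^jN/\la$. For $\la>1$, take $2^b\sim\la$ to get
$$v(\la)\lesssim2^{Ck}(j+b)^22^jN\la^{-1-3\sigma}+2^{j-b}N/\la\lesssim2^{Ck}j^22^jN\la^{-1-2\sigma}.$$
Integrating against $\la^{\sigma}d\la$ and dividing by $2^{jq}$ proves (\ref{decay}).

\subsection*{Step 6: the variation of $W^j$}
Let $H$ be a large constant, and take $b=0$ in Step 4. Put
$$\nu_J=\frac1{|J|}\int_{Z_J^j}\min\big(1,\|P_z-P_{\theta(z)}\|_J\big)d\mu,$$
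so that $\sum_J\nu_J|J|\lesssim jN$. By (\ref{triv}) and (\ref{frz}),
\begin{equation}\label{l1}
\|\b^j_{Q,S}\|_{S,1}\lesssim\sum_{\theta\in\Theta_j(S)}\Big|\sum_{S\subsetneq J\subset Q}f_{\theta,J}(c_S)\Big|+\sum_{S\subsetneq J\subset Q}\nu_J.
\end{equation}

We discard cubes of $\cD_k(I)$ in three rounds, each time together with their subcubes. In each round the discarded cubes cover a set of measure $O((Hj)^{-2})$. In particular, $I$ is never discarded if $H$ is large.

First discard $S$ if $\#\Theta_j(S)>(Hj)^22^jN$ or $\sum_{J\supset S}\nu_J>(Hj)^2jN$. The bound on the measure follows from (\ref{count}) and Chebyshev's inequality. Let $\cS\ni I$ be any family of remaining cubes, and let $S^+$ be the smallest cube of $\cS$ strictly containing $S$. We claim that
\begin{equation}\label{jump}
\sum_{S\in\cS\setminus\{I\}}|S|\|\b^j_{S^+,S}\|_{S,1}^2\le(Hj)^{-2}\Gamma^2,\qquad\text{where}\quad\Gamma=CH^2j^3N.
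\end{equation}
Group the cubes $J$ according to the smallest cube of $\cS$ containing them, and use (\ref{bes}) with an independent random sign for each group. This gives
$$\sum_\theta\sum_S|S|\Big|\sum_{S\subsetneq J\subset S^+}f_{\theta,J}(c_S)\Big|^2\lesssim2^{-j}N.$$
Also $\sum_S|S|\sum_{S\subsetneq J\subset S^+}\nu_J\le\sum_J\nu_J|J|\lesssim jN$. Now (\ref{jump}) follows from (\ref{l1}), the Cauchy-Schwarz inequality in $\theta$, and the two bounds satisfied by the remaining cubes.

Second, discard the maximal remaining cubes with $\|\b^j_{I,S}\|_{S,1}>\Gamma$. By (\ref{jump}), their total measure is at most $(Hj)^{-2}$.

Among the cubes that are left, construct $\{I\}=\cS_0\subset\cS_1\subset\cdots$ as follows. Going down from $I$, put $S$ into $\cS_l$ if $S\in\cS_{l-1}$ or $\|\b^j_{S^+,S}\|_{S,1}>2^{-l}\Gamma$, where $S^+$ refers to $\cS_l$. Then, for all $l$ and all remaining $J$,
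\begin{equation}\label{stop}
\|\b^j_{\pi_lJ,J}\|_{J,1}\le2^{-l}\Gamma,\qquad\sum_{S\in\cS_{l+1}\setminus\cS_l}|S|\le4^{l+1},
\end{equation}
the second estimate by (\ref{jump}).

Third, discard the cubes that, for some $l$, lie in more than $(Hj)^28^l$ cubes of $\cS_l$. The bound on the measure follows from (\ref{stop}). Let $\cG_j$ be the family of cubes that survive all three rounds.

Let $\cF_l=\cG_j\cap(\cS_l\setminus\cS_{l-1})$. Split $\cF_l$ according to the numbers $i$ and $i'$ of cubes of $\cS_l$ and of $\cS_{l-1}$ containing $S$. We get at most $(Hj)^464^l$ disjoint families. To each of them apply (\ref{decay}), with $\e_J=1$ if and only if $J$ lies in exactly $i'$ cubes of $\cS_{l-1}$. For this choice $\b_S=\b^j_{\pi_{l-1}S,S}$. Hence
$$\sum_{S\in\cF_l}|S|\|\b^j_{\pi_{l-1}S,S}\|_{S,q}^q\lesssim H^4j^664^l2^{Ck}2^{-j\sigma}N.$$
Combining this with (\ref{trace}), (\ref{stop}) and H\"older's inequality, we obtain
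\begin{multline*}
\sum_{S\in\cF_l}\int_{E_S}|W^j_S-W^j_{\pi_{l-1}S}|^3\\
\lesssim\Psi^3N^{3-3\gamma}(2^{-l}H^2j^3)^{3-3\tau}4^l\big(H^4j^664^l2^{Ck}2^{-j\sigma}\big)^{3\tau/q}.
\end{multline*}
The exponent of $2^l$ here is at most $-1+21\tau\le-\frac12$, and $\sigma\tau/q=\gamma$. By (\ref{inv}) and (\ref{stop}), inequality (\ref{chain}) applies to $(W^j_S)_{S\in\cG_j}$ with the families $\cS_l\cap\cG_j$. It yields
\begin{equation}\label{var2}
\|V_3^EW^j\|_{L^3}\lesssim\Psi N^{1-\gamma}H^3j^42^{-j\gamma}2^{C_3\tau k},
\end{equation}
where $C_3=C_3(n,d)$.

\subsection*{Step 7: conclusion}
Fix $\tau$ so small that also $A^{2\tau}\le2$ and $C_3\tau\le\delta$. Let ${\mathcal B}$ be the family of maximal cubes of $\cD_k(I)\setminus\bigcap_j\cG_j$. Their total measure is $O(H^{-2})$. Since $\|\a_S\|\le N$ and $[\a_S]_S\lesssim1$, the definition of capacity gives
$$\Big\|\sum_{S\in{\mathcal B}}\chi_{E_S}|\f_S|\Big\|_{L^3}\le CH^{-2/3}\Psi N^{1-\gamma}\le\tfrac16\Psi N^{1-\gamma}$$
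for a sufficiently large $H=H(n,d)$.

Let $t\in B$, and let $a$ be as in Step 1. If $J_a\in\bigcap_j\cG_j$, we use (\ref{young}). Otherwise $J_a\subset S$ for some $S\in{\mathcal B}$. Then $t\in E_S$ and $|\f(t)|\le|\f_S(t)|+V^E_{4/3}\f(t)$. In both cases
$$\chi_B|\f|\le L^{-1}\sum_jV_3^EW^j+C_2V^E_{4/3}\f+\sum_{S\in{\mathcal B}}\chi_{E_S}|\f_S|.$$
By (\ref{var2}), the first term has $L^3$ norm at most $\frac16\Psi N^{1-\gamma}$ if $L=C_{n,d,\delta}2^{\delta k}$ with a large enough constant. Together with (\ref{var1}) this proves (\ref{goal}), and hence Lemma \ref{key}. \qed

\section{Proofs of Theorems \ref{sparse} and \ref{lp}}
In this section the implied constants may also depend on $T$, and $\kappa=5\sqrt n$.

\begin{proof}[Proof of Theorem \ref{sparse}]
Let $x\in Q$. For almost all $x',x''\in Q$, the values of $\cC_T(f\chi_{\Rn\setminus\kappa Q})$ at $x'$ and $x''$ differ by at most
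$$\int_{\Rn\setminus\kappa Q}|K(x',y)-K(x'',y)||f(y)|dy\lesssim Mf(x).$$
So the first hypothesis of Theorem A holds for $U=\cC_T$. The second follows from Theorem \ref{main}.
\end{proof}

Let
$$\cC_T^*f(x)=\sup_{P\in\cP}\sup_{\e>0}\Big|\int_{|x-y|>\e}K(x,y)e^{iP(y)}f(y)dy\Big|,$$
and put $M_rf=M(|f|^r)^{1/r}$. By continuity, the supremum may be restricted to rational coefficients. Cotlar's inequality (see \cite[Section 4.2]{G}), applied to each $e^{iP}f$, gives
\begin{equation}\label{cot}
\cC_T^*f\lesssim M_{1/2}(\cC_Tf)+Mf.
\end{equation}

\begin{proof}[Proof of Theorem \ref{lp}]
Since $\|f\|_{\Phi,Q}\lesssim\langle f\rangle_{3/2,Q}$, Theorem \ref{sparse} and sparseness give $\int(\cC_Tf)|h|\lesssim\int M_{3/2}f\,Mh$. By duality, $\|\cC_T\|_{L^p\to L^p}\lesssim p$ for $p\ge2$. In particular, by (\ref{cot}), $\cC_T^*$ is bounded on $L^2$.

For $1<p\le2$ we first prove a restricted estimate. Let $|f|\le\chi_F$, and let $E$ be a set with $\rho=|F|/|E|\in(0,1]$. The set $\Omega=\{M\chi_E>\rho/2\}$ contains almost all of $E$, and $|\Omega|\lesssim|E|/\rho$. Take a Whitney decomposition $\{Q_i\}$ of $\Omega$ for which the cubes $\kappa Q_i$ have bounded overlap. Then $|E\cap Q_i|\lesssim\rho|Q_i|$.

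By the kernel estimates, $\cC_T(f\chi_{\Rn\setminus\kappa Q_i})\lesssim\inf_{Q_i}(\cC_T^*f+Mf)$ on $Q_i$. Therefore
$$\sum_i\int_{E\cap Q_i}\cC_T(f\chi_{\Rn\setminus\kappa Q_i})\lesssim\rho\int_\Omega(\cC_T^*f+Mf)\lesssim\rho|\Omega|^{1/2}|F|^{1/2}\lesssim|F|.$$
Next, $\|\chi_F\|_{\Phi,Q}\le\la+\log(e+1/\la)|F\cap Q|/|Q|$ for every $\la>0$. Taking $\la=\rho^2$ and using Theorem \ref{main}, we get
$$\sum_i\int_{Q_i}\cC_T(f\chi_{\kappa Q_i})\lesssim\rho^2|\Omega|+|F|\log(e/\rho)\lesssim|F|\log(e/\rho).$$
Thus $\int_E\cC_Tf\lesssim|F|\log(e|E|/|F|)$ if $|E|\ge|F|$. If $|E|<|F|$, the $L^4$ bound gives $\int_E\cC_Tf\lesssim|E|^{3/4}|F|^{1/4}$.

Consider the linear operator
$${\mathsf S}h(t)=\frac1t\int_0^th(s)ds+t^{-1/4}\int_t^\infty h(s)s^{-3/4}ds.$$
Since ${\mathsf S}\chi_{(0,b)}(t)\ge\min((b/t)^{1/4},b/t)$, the two estimates show that
$$\int_E\cC_Tf\lesssim\int_0^{|E|}{\mathsf S}\chi_{(0,|F|)}.$$
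A simple function can be written as $f=\sum_ic_i(\sgn f)\chi_{F_i}$ with $c_i>0$ and nested sets $F_i$. Its decreasing rearrangement is then $f^*=\sum_ic_i\chi_{(0,|F_i|)}$. By sublinearity, $\int_0^t(\cC_Tf)^*\lesssim\int_0^t{\mathsf S}f^*$ for all $t>0$. The Hardy-Littlewood-P\'olya principle and Hardy's inequalities (see \cite{BS}) now give
$$\|\cC_Tf\|_{L^p}\lesssim\|{\mathsf S}f^*\|_{L^p}\le(p'+4)\|f\|_{L^p}\qquad(1<p\le2).$$
The general case follows by density.
\end{proof}

\begin{remark}\label{trunc}
Theorems \ref{main} and \ref{lp} also hold for $\cC_T^*$. This follows from (\ref{cot}), because $M_{1/2}$ is bounded on $L^p$ uniformly in $p\ge1$. For the local estimate, apply Theorem \ref{main} on $3Q$, and note that $\cC_T(f\chi_Q)\lesssim\langle f\rangle_{1,Q}$ outside $3Q$.
\end{remark}

\section{Examples}

\begin{example}
Let $K$ be the convolution kernel of a Calder\'on-Zygmund operator. For fixed $x$, the function $y\mapsto P(x-y)$ is a polynomial of the same degree as $P$. So Stein's operator
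$$\sup_{\deg P\le d}\,\sup_{\e>0}\Big|\int_{|y|>\e}e^{iP(y)}K(y)f(x-y)dy\Big|$$
coincides with $\cC_T^*$. It maps $L\log L$ into $L^1$ locally, and its $L^p$ norm is $O(p^2/(p-1))$. The same is true for the smaller operators studied in \cite{Sj,SW,FKL}.
\end{example}

\begin{example}
Let $n=d=1$ and $T=H$. On $[-\pi,\pi]$ the Dirichlet kernel differs from $\frac{\sin mt}{\pi t}$ by a function bounded uniformly in $m$. Hence the partial sums of a Fourier series satisfy
$$\Big\|\sup_m|S_mf|\Big\|_{L^1({\mathbb T})}\le C\|f\|_{L\log L({\mathbb T})}.$$
This special case of Theorem \ref{main} is the inequality of \cite[Conjecture 2]{Li2}, and it implies the convergence theorem of \cite{O}. By Theorem \ref{lp}, the $L^p$ norm grows like $(p-1)^{-1}$ as $p\to1$, rather than like $(p-1)^{-2}$, as was suggested in \cite{Le}.
\end{example}

\begin{example}
Since $P=0$ is allowed, $\cC_Hf\ge|Hf|$. For $f=\chi_{[0,\e]}$ and $x>\e$ we have $|Hf(x)|\ge\e/(\pi x)$. Thus
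$$\int_0^1\cC_Hf\ge\frac{\e}{\pi}\log\frac1\e,\qquad\|\cC_Hf\|_{L^p}\ge\frac{1}{\pi(p-1)^{1/p}}\|f\|_{L^p}.$$
So $\Phi$ in Theorem \ref{main} cannot be replaced by any Young function that is $o(t\log t)$, and Theorem \ref{lp} is sharp as $p\to1$. The logarithmic singularity of $Hf$ at the origin shows that it is also sharp as $p\to\infty$.
\end{example}

\end{document}
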